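# The Price of Obviousness in XOS Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the best welfare approximation of a randomized obviously strategy-proof mechanism for $n$ XOS bidders and $m$ items is $\Theta(\min\{\sqrt n,\log\log m\})$. The lower bound allows unlimited computation and communication, and it also applies to subadditive bidders. The best previous lower bound was $8/7$. The same construction determines the optimal ratio of truthful secretary mechanisms for XOS bidders, and the number of samples needed for a truthful constant-factor prophet inequality.

## 1. Introduction

There are $n$ bidders and a set $M$ of $m$ items. A valuation is *XOS* if it is the maximum of finitely many nonnegative additive functions, called *clauses*. XOS valuations are subadditive. The VCG mechanism maximizes welfare truthfully. We ask how much welfare is lost if the mechanism must be *obviously strategy-proof* (OSP) [Li17].

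### Previous results

Ron [Ron24] showed that deterministic OSP mechanisms cannot beat the ratio $\min\{m,n\}$. Ron and Schoepflin [RS25] studied *universally* OSP mechanisms, which are distributions over deterministic ones. For additive and for unit-demand bidders they proved constant upper bounds and a lower bound of $8/7$. They asked whether richer complement-free classes admit a constant ratio or a super-constant lower bound. A super-constant lower bound was recently proved in a different setting, with single-parameter bidders and downward-closed constraints [Clk26].

A line of truthful mechanisms based on sampling and posted prices, beginning with [DNS06], reached $O((\log\log m)^2)$ for XOS bidders and $O((\log\log m)^3)$ for subadditive bidders [AKS21]. The latter mechanism is universally OSP [RS25]. The state of the art for XOS bidders consists of two universally truthful online posted-price mechanisms of Rubinstein and Singla [RuS26, Theorems 1.1 and 1.2]:

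- For worst-case valuations in random order, the ratio is $O(\log\log m)$.
- For independent valuations in a fixed order, the ratio is $2+\varepsilon$, using $O_\varepsilon(\log\log m)$ samples per bidder.

Without incentive constraints, constant ratios are possible in random order [KRTV13] and with a single sample [DKLRS24].

### New results

**Theorem 1.** For $n\ge1$ and $m\ge4$, the best approximation ratio for XOS bidders of a universally OSP, individually rational mechanism with nonnegative payments is
$$\Theta\big(\min\{\sqrt n,\ \log\log m\}\big).$$
The lower bound holds even on a finite domain of XOS valuations.

The lower bound and the $O(\sqrt n)$ upper bound are new. The theorem answers the question of [RS25] for XOS and subadditive bidders. With [AKS21], it shows that the optimal ratio for subadditive bidders, as a function of $m$, is $(\log\log m)^{\Theta(1)}$.

Call a mechanism *online* if it fixes each bidder's bundle and payment on her arrival.

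**Theorem 2.** Consider universally truthful online mechanisms for XOS bidders.

1. For worst-case valuations in random order, the best ratio is $\Theta(\min\{\sqrt n,\log\log m\})$.
2. For independent valuations with $s\ge1$ samples per bidder, the ratio is $\Omega(\sqrt{(\log\log m)/s})$ in the worst case over the number of bidders. Hence $\Theta(\log\log m)$ samples are necessary and sufficient for a constant ratio.

Both results of [RuS26] quoted above are therefore asymptotically optimal, even among mechanisms that post arbitrary bundle prices. Our lower bound does not cover submodular bidders, or offline truthful mechanisms that are not OSP.

### Idea of the proof

We first reduce OSP mechanisms to mechanisms that offer menus in sequence.

In the hard instance, each bidder wants private *prizes* at many value scales. Each item has a set $U$ of informed bidders, and any $d$ of them together know $d$ digits of its scale. An informed bidder *raids* the item: she values it just below the lowest scale consistent with the digits available to her. To stop raids, the mechanism must use information learned from other bidders.

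Using this information leaks it. A valuation can contain a *lock*, whose best clause changes when the menu distinguishes items by what a particular other bidder knows. This signal is very weak, but *ladders* amplify it, using the fact that earlier sales are irrevocable. The amplified signal switches on sharper raids.

The reduction is in the spirit of the millipede games of [PT23]. The locks borrow ideas from fuzzy commitments [JW99] and from tracing attacks in adaptive data analysis [HU14]. The digits mirror the price search of [AKS21].

## 2. From OSP mechanisms to menus

A deterministic mechanism is a perfect-information game tree with a prescribed strategy for each valuation, as in [RS25]. The *play* of a profile $v$ ends at a leaf, which gives bidder $i$ an outcome $o_i(v)=(T,p)$. Write $v_i(T,p)=v_i(T)-p$. We use only this immediate consequence of OSP:
$$\text{if the plays of $v,v'$ split at a node of bidder $i$, then } v_i(o_i(v))\ge v_i(o_i(v')).\tag{1}$$

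A *menu* is a function $\pi:2^M\to\mathbb R\cup\{+\infty\}$ that is finite somewhere. A *menu system* specifies a menu $\pi_{t,S}[v_S]$ for every bidder $t$, set $S\subseteq[n]\setminus\{t\}$, and valuations $v_S$.

An allocation $(T_1,\dots,T_n)$ is *serial* at $v$ if the bidders can be ordered so that each $T_t$ maximizes $v_t-\pi_{t,S}[v_S]$, where $S$ is the set of predecessors of $t$. The order may depend on the entire profile.

Our main technical result is the following.

**Theorem 3.** Let $q$ be a sufficiently large integer and $n=q^2$. There is a finitely supported distribution of rational XOS profiles on $m\le 2^{2^{7q}}$ items with these properties.

1. Always $v_t(M)\le 2n$, and there are disjoint bundles $O_t$ with $v_t(O_t)\ge n/2$.
2. For every menu system, with probability at least $1-1/n$, every serial allocation has welfare at most $6qn$.

In particular, any rule that outputs serial allocations for a fixed menu system has expected welfare at most $7qn$.

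**Lemma 4.** Let $V=V_1\times\dots\times V_n$ be a finite set of integer-valued XOS profiles, with values at most $b$. Put $C=m!(b+1)$. Consider a deterministic mechanism that is OSP, is individually rational, and has nonnegative payments on all integer-valued XOS valuations bounded by $C+b$. There is a menu system for which its allocation is serial at every $v\in V$.

*Proof.* Round all payments down. Since values are integers, this preserves (1), individual rationality and nonnegativity. Consider the finite subtree visited by profiles in $V$. Call a child of an $i$-node *safe* if $v_i(o_i(v))\ge v_i(o_i(u))$ for all $v,u\in V$ whose plays visit it.

We claim that each node has at most one unsafe child. Suppose an $i$-node has two, $y_1$ and $y_2$. For $e=1,2$, choose $v^e,u^e\in V$ visiting $y_e$ such that $o^e=o_i(u^e)=(T_e,p_e)$ satisfies
$$v_i^e(o^e)>v_i^e(o_i(v^e)).$$
Individual rationality and nonnegativity give $T_e\ne\emptyset$ and $0\le p_e\le b$. Say that $(T,p)$ *dominates* $o^e$ if $T\supseteq T_e$ and $p\le p_e$. By (1), no play that equals the play of $v^e$, or splits from it at an $i$-node, gives $i$ an outcome dominating $o^e$.

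Pick $j_e\in T_e$ and define
$$\phi(T)=\max_{e=1,2}\Big(C\,\frac{|T\cap T_e|}{|T_e|}+p_e\mathbf 1[j_e\in T]\Big).$$
This valuation is in the domain, and $\phi(o^e)\ge C$. Since $C/m>b$, any outcome with nonnegative payment and $\phi$-utility at least $C$ dominates $o^1$ or $o^2$.

The strategy of $\phi$ is consistent with the path to at most one of $y_1,y_2$. Say it is inconsistent with the path to $y_2$. Then the play of $(\phi,v^1_{-i})$ splits from those of $u^2$ and $v^2$ at an $i$-node. By (1) its outcome has $\phi$-utility at least $C$. It cannot dominate $o^2$, so it dominates $o^1$. But this play either equals that of $v^1$ or splits from it at an $i$-node. This contradiction proves the claim.

At each node designate one move as *pass*, so that all other children are safe. Given $S$ and $v_S$, consider the path on which members of $S$ follow their strategies and everyone else passes. It stays in the subtree, because the profiles visiting a node form a product set. For $t\notin S$, collect her outcome at the end of this path and her outcomes in all plays from $V$ that leave the path at a $t$-node. Let $\pi_{t,S}[v_S](T)$ be the least payment with which $T$ appears in this collection.

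Given $v\in V$, order the bidders by their first non-pass move, placing those who always pass last. Let $S$ be the predecessors of $t$. The play of $v$ follows the path for $(S,v_S)$ until $t$ first fails to pass, or to the end if she always passes. So her outcome is in the collection. Every other collected outcome comes from a play that either visits the safe child she moved to, or splits from the play of $v$ at a $t$-node. Her outcome is therefore a best one. ∎

## 3. A comparison lemma

For a bundle $T$ and a nonempty set $X$, write $f_T(X)=|T\cap X|/|X|$. The next lemma lets us handle arbitrary menus. If a menu cannot distinguish two large sets, the bidder takes almost as large a fraction of the set she values more.

**Lemma 5.** Fix $F:2^M\to\mathbb R\cup\{-\infty\}$, finite somewhere. Partition a fixed subset of $M$ uniformly at random into sets $X,Y$ of prescribed sizes, both at least the integer $N$. Let $z<z'$, $\gamma>0$ and $0\le\delta\le\gamma N(z'-z)/4$. With probability at least $1-4e^{-\gamma^2N/32}$, every $T$ that maximizes
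$$F(T)+z|T\cap X|+z'|T\cap Y|$$
to within $\delta$ satisfies $f_T(Y)\ge f_T(X)-\gamma$.

*Proof.* Let $\Phi$ be the maximum. If a violating $T$ exists, fix one. Sample $x_1,\dots,x_N$ from $X$ and $y_1,\dots,y_N$ from $Y$, without replacement. Let $\Phi'$ be the maximum after exchanging every $x_i$ with $y_i$ in the partition.

By Hoeffding's inequality, except with probability $2e^{-\gamma^2N/8}$, the violating $T$ contains at least $\gamma N/2$ more of the $x_i$ than of the $y_i$. In that case
$$\Phi'-\Phi\ge(z'-z)\gamma N/2-\delta\ge(z'-z)\gamma N/4.$$

To bound the probability of this last event, condition on the unordered pairs $\{x_i,y_i\}$ and on the sides of all other items. The orientations of the pairs are independent fair bits, and each affects the maximum by at most $z'-z$. The variables $\Phi$ and $\Phi'$ have the same mean. McDiarmid's inequality bounds the probability by $2e^{-\gamma^2N/32}$. ∎

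## 4. The hard distribution

Throughout, $q$ is sufficiently large, $n=q^2$, $D=2q$, and logarithms are binary. We abbreviate $U\cup\{t\}$ to $U+t$.

### 4.1 Cells and parameters

The set of *scales* is
$$\Lambda=\{\lambda\in\mathbb Z_{\ge0}^D:|\lambda|\le2D\},$$
where $|\lambda|$ is the digit sum. We have $|\Lambda|=\binom{3D}{D}\le64^q$. Let $\operatorname{rk}(\lambda)\in\{1,\dots,|\Lambda|\}$ be the lexicographic rank.

Items are divided into *markets* $g=1,\dots,n$. A *cell* is a triple $c=(g,U,\lambda)$ with $U\subseteq[n]$, $|U|\le D$ and $\lambda\in\Lambda$. It is *inner* if $|U|<D$ and $|\lambda|<2D$. Its weight is
$$\omega(c)=q^{-|U|}(1-1/q)^{n-|U|}\,2^{-|\lambda|-D}.$$

This is the probability of $(U,\lambda)$ when each bidder joins $U$ independently with probability $1/q$, and each digit independently equals $a$ with probability $2^{-a-1}$. A digit has mean 1 and variance 2. By Chebyshev's inequality, the events $|U|\ge D$ and $|\lambda|\ge2D$ each have probability at most $1/q$. So in every market, for every $t$,
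$$\text{the inner cells with } t\notin U \text{ have total weight at least } 1-3/q.\tag{2}$$

Define
$$E=(2q)^{5n^2},\qquad \gamma=1/E,\qquad K=E^6,\qquad R=K^{2|\Lambda|},$$
$$\varepsilon_g=R^{-2(n+1-g)},\qquad s_{n+1}=1,\qquad s_g=R^2\varepsilon_g^{-(n+1)}s_{g+1}.$$
For $1\le j\le n$, define set sizes and per-item values by
$$N_g=\varepsilon_gs_g,\qquad N_{g,j}=\varepsilon_g^{\,j}N_g,\qquad w_g(\lambda)=\frac{K^{2\operatorname{rk}(\lambda)}}{s_g},\qquad z_{g,j}=\frac{1}{E^2N_{g,j}}.$$
For large $q$, the number $R$ exceeds any fixed power of $E$. We will also use
$$\varepsilon_g\le R^{-2},\qquad N_{g,n}=R^2s_{g+1},\qquad K^2/s_g\le w_g(\lambda)\le R/s_g<z_{g,j}.$$

### 4.2 Items

Every item has a *type*
$$\langle U,\lambda\rangle:=\big(U,(\lambda_1,\dots,\lambda_{|U|})\big).$$
A type retains only the first $|U|$ digits of the scale.

A *lock* is a list of disjoint ordered pairs $(a,b)$ of items. It has an *owner* and a *label*, which are distinct bidders, and a *level* $z>0$.

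Each of the following objects is made of new items in market $g$.

**Stocks.** Every cell $(g,U,\lambda)$ has a stock of $N_g$ items of type $\langle U,\lambda\rangle$.

**Prizes.** For every inner cell $c=(g,U,\lambda)$ and every $t\notin U$, bidder $t$ has a prize of $\omega(c)/w_g(\lambda)$ items of type $\langle U,\lambda\rangle$. Since $E\omega(c)$ is a positive integer, this size is an integer and is at least $s_g/(ER)\ge N_g$.

**Routes and weak locks.** There is a route $(t,c,W)$ for every inner cell $c=(g,U,\lambda)$, every $t\notin U$ and every $W\subseteq U$. Let $\mu$ be $\lambda$ with digit $|W|+1$ increased by one.

Start at type $\langle U,\lambda\rangle$ and remove the members of $U\setminus W$ one at a time. This reaches $\langle W,\lambda\rangle=\langle W,\mu\rangle$. Then reinsert them one at a time, using scale $\mu$. We obtain types
$$\tau_0=\langle U,\lambda\rangle,\ \tau_1,\ \dots,\ \tau_h=\langle U,\mu\rangle,\qquad h=2|U\setminus W|.$$
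Step $e\in[h]$ has a *weak lock* with $N_g$ pairs $(a,b)$ of types $(\tau_{e-1},\tau_e)$. Its owner is $t$, its level is $4^ew_g(\lambda)$, and its label is the bidder removed or inserted at that step. The *target* of the route is the stock of the cell $(g,U+t,\mu)$.

**Ladders and strong locks.** There is a ladder for every inner cell $c=(g,U,\lambda)$, every label $k\in U$, and every nonempty sequence $t_1,\dots,t_r$ of distinct bidders outside $U$. Note that $r<n$.

The ladder consists of disjoint sets $A_1,\dots,A_r,B_1,\dots,B_{r+1}$ of type $\langle U,\lambda\rangle$. Sets with index $j$ have size $N_{g,j}$. For $j\le r$, a *strong lock* pairs $A_j$ with $B_j$. Its owner is $t_j$, its label is $k$, and its level is $z_{g,j}$. Put
$$P_j=B_{j+1}\cup\dots\cup B_{r+1}.$$

**Size.** There are at most $n2^n64^q$ cells. Each has at most $n2^n$ routes and $n(n+1)^n$ ladders. So the total number of cells, prizes, routes, ladders and locks is at most $n^{2n}$. Market $g$ has at most $EN_g$ items outside prizes and at most $ns_g/K^2$ inside, hence at most $s_g$ items. Since $s_1\le R^{2n^3}$,
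$$\log m\le1+2n^3\log R\le2^{7q}.$$

**Names.** In each market, assign public names to the items by an independent uniformly random bijection with a fixed set $M_g$. Valuations and menus are functions on subsets of $M=\bigsqcup_g M_g$. We identify vectors indexed by names with additive functions.

### 4.3 Baits and raids

Fix an inner cell $c=(g,U,\lambda)$, a bidder $t\notin U$ and a label $k\in U$. The *bait* of $(t,c,k)$ is the following vector. For each ladder of $(c,k)$ in which $t=t_j$, it gives value $4z_{g,j}$ to every item of $P_j$. It is zero elsewhere. Since $|P_j|\le2N_{g,j+1}$, its total value is at most $E\cdot8\varepsilon_g/E^2\le\varepsilon_g$.

Let $\mathcal B_g$ be the set of all vectors on $M_g$ with entries in $\{0,4z_{g,1},\dots,4z_{g,n}\}$ and total at most $\varepsilon_g$. Each has at most $N_{g,1}$ nonzero entries, so $\log|\mathcal B_g|\le EN_{g,1}$.

A *raid* is a triple $(t,g,G)$, where $G$ is a possibly empty set of strong locks owned by $t$, in markets before $g$, with distinct labels. There are at most $n^2(n^{2n}+1)^n\le E$ raids. Let $L$ be the set of labels of $G$, so $t\notin L$.

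The *raid vector* is supported on the items of market $g$ whose type $\langle U,\nu\rangle$ has $t\in U$. It gives such an item the value
$$w_g(\nu_1,\dots,\nu_{|U\cap L|+1},0,\dots,0)/K.$$
This depends only on the type, because $|U\cap L|+1\le|U|$. On a prize of scale $\lambda$, it is at most $w_g(\lambda)/K$. So the vector has total at most $n/K+ER\varepsilon_g\le E^{-5}$.

Let $\mathcal A_g$ be the set of all vectors on $M_g$ with entries in $\{0\}\cup\{w_g(\lambda)/K:\lambda\in\Lambda\}$ and total at most $E^{-5}$. Then $\log|\mathcal A_g|\le Es_g$. Identify $\mathcal A_g$ with a cyclic group by an arbitrary fixed bijection.

For each raid with $G\ne\emptyset$, independently split its vector into uniformly random *shares*, one for each lock of $G$, whose group sum is the vector. Any proper subset of the shares is uniform and independent of the vector.

### 4.4 Tables and valuations

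Each lock has a *message* in a space $\mathcal Y$.

- A weak lock's message is the bait of its owner, cell and label. Here $\mathcal Y=\mathcal B_g$.
- A strong lock's message is the tuple of all its shares. Here $\mathcal Y$ is the product of the corresponding groups, so $\log|\mathcal Y|\le E^2s_{g+1}$.

An *entry* consists of an element of $\mathcal Y$ and a *transversal*, which chooses one item from each pair. The *true entry* consists of the lock's message and the transversal choosing every $a$. A *decoy* is a uniformly random entry.

Each lock has a *table* of $H=2^{4E}|\mathcal Y|$ entries. The true entry is at a uniformly random position, and the others are independent decoys. The bounds above give
$$\log H\le N_g/R\ \text{ for weak locks},\qquad \log H\le N_{g,n}/R\ \text{ for strong locks}.\tag{3}$$
A decoy's transversal can be generated on the items before naming, or on the unordered pairs of names afterwards. We use whichever is convenient.

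A *configuration* of bidder $t$ chooses one table entry for each lock she owns. A lock is *open* if the position of the true entry is chosen, and *closed* otherwise. The clause of the configuration is the sum of these vectors:

1. Value $w_g(\lambda)$ on every item of her prize in each cell $(g,U,\lambda)$.
2. For each of her locks, value $2z$ on the chosen transversal and $z$ on its other items, where $z$ is its level.
3. For each of her weak locks, the vector in the chosen entry.
4. For each of her raids, the element of $\mathcal A_g$ given by the group sum of the relevant shares in the chosen entries. For $G=\emptyset$, use the raid vector itself.
5. A noise vector $\xi_t$, common to all her clauses. Its coordinates are independent and uniform on $\{1,\dots,J\}/(2mJ)$, where $J=4^m2^E$.

The valuation $v_t$ is the maximum of these clauses.

In any clause, parts 2–4 total $O(1/E)$ and part 5 totals at most $1/2$. Thus everything except part 1 totals at most 1. A prize in cell $c$ contributes $\omega(c)$, and all prizes are disjoint. Together with (2), this proves part 1 of Theorem 3.

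## 5. Analysis

### 5.1 Closed locks

Consider a decoy of a lock with $N$ pairs and level $z$. Among the pairs in which it chooses $b$, let $A^-$ be the set of first members and $B^+$ the set of second members. The decoy gives these items values $z$ and $2z$, respectively. Call it *balanced* if $|A^-|=|B^+|\ge N/4$.

**Lemma 6.** Suppose a configuration attains $v_t(T)$ and chooses a balanced decoy for some lock. Then $f_T(B^+)\ge f_T(A^-)-\gamma$.

*Proof.* Switch this lock to its true entry. Part 2 of the clause gains $z(|T\cap A^-|-|T\cap B^+|)$ on $T$. The other parts lose at most $\ell$, where $\ell=\varepsilon_g$ for a weak lock and $\ell=E^{-4}$ for a strong lock. The switch cannot increase the value, so
$$f_T(A^-)-f_T(B^+)\le4\ell/(zN).$$
For weak locks $zN\ge K^2\varepsilon_g$, and for strong locks $zN=E^{-2}$. In both cases the bound is at most $\gamma$. ∎

### 5.2 Comparisons

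**Lemma 7.** Fix a menu system. With probability at least $1-1/n$, all decoys are balanced and the following holds for all $t$ and all $S\not\ni t$.

The maximizer $T$ of $v_t-\pi_{t,S}[v_S]$ is unique. For every configuration attaining $v_t(T)$, we have $f_T(Y)\ge f_T(X)-\gamma$ for each of the following pairs $(X,Y)$.

*Pairs on a route $(t,c,W)$ with $c=(g,U,\lambda)$, all of whose locks are closed.* Let $X_0$ be the prize of $t$ in $c$, and let $X_e$ be the set $B^+$ of lock $e$.

- **(a)** $X=X_{e-1}$, and $Y$ is the set $A^-$ of lock $e$.
- **(b)** $X=X_h$, and $Y$ is the target. Here we require some raid $(t,g,G)$ whose locks are all open and whose label set $L$ satisfies $L\cap U=W$.

*Pairs on a ladder of $(c,k)$ in which $t=t_j$, her strong lock is closed, and $t_{j+1},\dots,t_r\notin S$.*

- **(c)** $X$ is her prize in $c$, and $Y$ is the set $A^-$ of this lock.
- **(d)** $X$ is the set $B^+$ of this lock, and $Y=P_j$. Here we require one of her weak locks with cell $c$ and label $k$ to be open.
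- **(e)** $X=P_j$ and $Y=B_{r+1}$.

*Proof.* A decoy is unbalanced with probability at most $e^{-N/8}$. By (3), all decoys are balanced except with probability $Ee^{-R}$. For fixed $t,S$, the noise $\xi_t$ makes two given finitely priced bundles tie with probability at most $1/J$. So all maximizers are unique except with probability $E2^{-E}$.

Fix $t,S$ and a set $\sigma$ of her locks. For a comparison of kind (a)–(d), also fix the at most two balanced decoys that define $X$ and $Y$, generating them before the naming. Let $v^*$ be the maximum of the clauses that use these decoys and have open set exactly $\sigma$.

If such a configuration attains $v_t(T)$, then $T$ also maximizes $v^*-\pi_{t,S}[v_S]$. It therefore suffices to treat each $v^*$ and take a union bound.

**Comparisons (a), (c) and (d).** Here $X$ and $Y$ have the same type. Permuting names within $X\cup Y$ preserves every raid vector, so we may hold all shares fixed. We also hold the noise and the decoy messages fixed.

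Such a permutation preserves $v_S$. In (a) and (c), the two sets meet no bait and no prize or lock of another bidder. In (d), the only ladder participants in $S$ are bidders $t_i$ with $i<j$. Their locks avoid $X\cup Y$, and their baits are constant on $X\cup Y\subseteq P_i$.

Consequently,
$$v^*(T)-\pi_{t,S}[v_S](T)=F(T)+z|T\cap X|+z'|T\cap Y|,\tag{4}$$
where $F$ is unchanged by these permutations. The values are as follows, with $w=w_g(\lambda)$.

| Comparison | $z$ | $z'$ |
|---|---|---|
| (a), $e=1$ | $w$ | $4w$ |
| (a), $e>1$ | $2\cdot4^{e-1}w$ | $4^ew$ |
| (c) | $w$ | $z_{g,j}$ |
| (d) | $2z_{g,j}$ | a positive integer multiple of $4z_{g,j}$ |

In each case $z<z'$. Given $F$ and the set of names of $X\cup Y$, the partition is uniform. So Lemma 5 applies with $\delta=0$, taking $N=N_g/4$ in (a) and $N=N_{g,n}/4$ in (c) and (d). By (3), and since $N\ge R^2/4$, the union bound over decoys costs at most
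$$2^{8N/R}\cdot4e^{-\gamma^2N/32}\le e^{-R}.\tag{5}$$

**Comparison (e).** Since $t_{j+1},\dots,t_r\notin S$, permuting names within $P_j$ preserves both $v_S$ and $v_t$. It therefore preserves the lexicographically first maximizer. Given that maximizer and the names of $P_j$, the set $B_{r+1}$ is a uniform subset of $P_j$ of size at least $R^2$. Hoeffding's inequality bounds the failure probability by $e^{-R}$.

**Comparison (b).** Now the types are $\langle U,\mu\rangle$ and $\langle U+t,\mu\rangle$. We must show that the other bidders' valuations do not distinguish them. The definition of a raid vector gives this fact:

> $(*)$ A raid vector of a bidder other than $t$, whose label set omits $t$, gives equal values to the types $\langle U',\nu\rangle$ and $\langle U'+t,\nu\rangle$.

We will show that their remaining raid vectors are statistically hidden. Fix the market $g$ as well as $t,S,\sigma$.

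*Step 1: trim the raids of $t$.* Let $Z$ be the set of items in weak locks with label $t$ in markets before $g$. A raid of $t$ with $G\subseteq\sigma$ contributes its true vector to every clause of $v^*$. Set each such vector to zero on $Z$, and call the resulting valuation $\tilde v$.

A raid in market $g'<g$ loses at most $EN_{g'}R/s_{g'}\le E\varepsilon_g/R$. Hence $0\le v^*-\tilde v\le\varepsilon_g$. It suffices to prove (b) for all bundles that maximize $\tilde v-\pi_{t,S}[v_S]$ to within $\varepsilon_g$.

Define the *record* to consist of the following data, expressed in names:

- the entire naming of market $g$;
- all prizes, all noise vectors, and the unordered pairs of all locks;
- the other bidders' tables, and their raid vectors for $G=\emptyset$;
- the decoys of $t$, and the true transversals and baits of locks in $\sigma$;
- for each raid of $t$, the trimmed vector if $G\subseteq\sigma$, and otherwise its shares in locks of $\sigma$.

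The record determines $v_S$. It also determines $\tilde v$, $X$ and $Y$ for every route of $t$ in market $g$ and every choice of decoy. So it determines whether any of these comparisons fails. Whenever the record contains only a proper subset of a raid's shares, we may generate those shares uniformly and independently of everything else.

*Step 2: erase the locks labelled $t$.* Replace the true entry by a fresh decoy in each lock with label $t$ in markets before $g$. None of these locks is owned by $t$. Proceed in increasing order of market, treating weak locks before strong locks within a market. We claim that each replacement changes the law of the record by at most $2^{-2E}$ in total variation.

Consider the next lock, in market $g'$. Exchange the names of the two items in one of its pairs. This preserves its message. It also preserves everything in the record except its true transversal, for the following reasons.

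- If the lock is weak, its items lie in no bait. The raids of $t$ are trimmed on these items or have a missing share. Other bidders' raids that omit the label $t$ are unchanged by $(*)$. Their raids in market $g'$ that use the label $t$ have already lost a share in an earlier market.
- If the lock is strong, the two items have the same type and lie outside $Z$. So all raid vectors, trimmed or not, are unchanged. The only baits meeting the pair belong to weak locks labelled $t$ in market $g'$, and these have already been erased.

Thus, given the message $y$ and the record outside this table, the true transversal is uniform. Relative to a table of decoys only, the table then has density
$$\frac{|\mathcal Y|}{H}\cdot\#\{\text{entries with message }y\}.$$
Under the all-decoy law, this density has mean 1 and variance at most $|\mathcal Y|/H=2^{-4E}$. The claim follows by Cauchy–Schwarz. All the replacements together cost at most $E2^{-2E}$.

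*Step 3: compare.* After the replacements, every raid in market $g$ that uses the label $t$ has a missing share. By $(*)$, permuting names within $X\cup Y$ now preserves $v_S$.

The true raid vectors of $t$ vanish on $X$ and are constant on $Y$. Hence (4) holds for $\tilde v$, with $F$ invariant and $z\le2\cdot4^{2D}w_g(\lambda)$. The raid required in (b) gives
$$z'\ge w_g(\mu_1,\dots,\mu_{|W|+1},0,\dots,0)/K\ge Kw_g(\lambda),$$
because this padded scale is lexicographically greater than $\lambda$.

So $z'-z\ge w_g(\lambda)\ge K^2/s_g$. Lemma 5 applies with $N=N_g/4$ and $\delta=\varepsilon_g$, and (5) again covers the union over decoys.

**Total error.** There are at most $E$ triples $(t,S,g)$, at most $2^E$ sets $\sigma$, and $O(E)$ comparisons before the choice of decoys. We pay for Step 2 once for each $(t,S,g,\sigma)$. The total failure probability is
$$O\big(E^22^Ee^{-R}+E^22^{-E}\big)\le1/n.\qquad∎$$

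### 5.3 Proof of Theorem 3, part 2

Assume the event of Lemma 7 and fix a serial allocation $(T_t)$. For each $t$, fix a configuration attaining $v_t(T_t)$.

For $1\le g\le n+1$, let $L_{t,g}$ be the set of labels of her open strong locks in markets before $g$. These sets increase with $g$. For an inner cell $c=(g,U,\lambda)$ with $t\notin U$, let $x_{t,c}$ be the fraction of her prize that she receives. The welfare is at most
$$n+\sum_{t,c}\omega(c)x_{t,c}.$$
We divide the pairs $(t,c)$ into three classes.

**Class 1: $U$ meets $L_{t,g+1}\setminus L_{t,g}$.** For fixed $t$, each label $k$ is new in at most one market. The cells of that market with $k\in U$ have weight at most $1/q$. This class contributes at most $n\cdot n/q=qn$.

For the remaining pairs, consider the route $(t,c,W)$ with $W=U\cap L_{t,g}$.

**Class 2: some lock on this route is open.** Choose one, and charge $(t,c)$ to its label $k\in U\setminus L_{t,g}$. The pair is not in Class 1, so all strong locks of $t$ in market $g$ with label $k$ are closed.

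Fix $(c,k)$. Let $t_1,\dots,t_r$ be the bidders charged to it, listed in the serial order, and consider the ladder for this sequence. For each $j$, apply (c), Lemma 6, (d) and (e) in turn. This gives
$$f_{T_{t_j}}(B_{r+1})\ge x_{t_j,c}-4\gamma.$$
The bundles are disjoint, so $\sum_jx_{t_j,c}\le1+4n\gamma\le2$. In each market, $\sum_c\omega(c)|U|\le q$. This class contributes at most $2qn$.

**Class 3: all locks on the route are closed.** Choosing one open strong lock before market $g$ for each label in $L_{t,g}$ gives the raid required in (b). Apply (a) and Lemma 6 alternately along the route, and then apply (b). With $c'=(g,U+t,\mu)$ and $2h+1\le9q$, we obtain
$$f_{T_t}(\text{stock of }c')\ge x_{t,c}-9q\gamma.$$

For fixed $t$, the map $c\mapsto c'$ is injective: $c'$ determines $g$ and $U$, hence $W$, hence $\lambda$. Also $\omega(c)=2(q-1)\omega(c')$. Since the bundles are disjoint, this class contributes at most
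$$2q\sum_{c'}\omega(c')\sum_tf_{T_t}(\text{stock of }c')+9q\gamma n^2\le2qn+1.$$

The welfare is therefore at most $5qn+n+1\le6qn$. ∎

## 6. Proofs of the main theorems

### Lower bounds in Theorems 1 and 2(1)

Take $q=\min\{\lfloor\sqrt n\rfloor,\lfloor(\log\log m)/7\rfloor\}$. If $q$ is below the constant required by Theorem 3, there is nothing to prove. Otherwise use that distribution, giving surplus bidders and items value zero and discarding them. We may thus assume $n=q^2$.

Scale the valuations to integers and let $V_i$ be the support of $v_i$. By Lemma 4, every deterministic OSP mechanism as in Theorem 1 outputs serial allocations for some menu system.

The same holds for a deterministic truthful online mechanism with a fixed arrival order. Given the earlier reports, the outcomes a bidder can obtain form a menu, and truthfulness says that she receives a best one.

In the original units, the expected welfare in both cases is at most $7qn$, while the optimum is always at least $n^2/2$. Now average over the mechanism's coins and the arrival order. Some fixed profile has ratio at least $q/14$.

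### Upper bounds in Theorems 1 and 2(1)

A deterministic truthful online mechanism is OSP, because each bidder moves once and later moves do not affect her outcome. So the random-order posted-price mechanism of [RuS26] gives the bound $O(\log\log m)$ in both theorems.

For the bound $O(\sqrt n)$, we apply the symmetry argument of [KRTV13] to disjoint blocks. If $n\le3$, give all items to the first bidder in a random order. Otherwise put $k=\lfloor\sqrt n\rfloor$ and use the first $\lfloor k/2\rfloor$ blocks of $k$ bidders in a random order.

In each block, the first $k-1$ bidders report their valuations and receive nothing. The last bidder receives her VCG bundle and pays her VCG price in the auction of the unsold items among this block. Ties are broken independently of the order within the block. This mechanism is online, universally truthful and individually rational, and its payments are nonnegative.

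Condition on the blocks as sets. The last bidder of each block is uniform, so each block sells a given item with probability at most $1/k$. Each item is therefore available to each block with probability at least $1/2$.

Let $(O_i)$ be an optimal allocation, and take a clause attaining each $v_i(O_i)$. These clauses show that a block's expected optimum on the unsold items is at least $\frac12\sum_{i\in\text{block}}v_i(O_i)$. The last bidder receives a $1/k$ fraction of the block's optimum in expectation. Removing the conditioning, each block contributes at least $\mathrm{OPT}/(2n)$. The total is $\Omega(\mathrm{OPT}/\sqrt n)$.

### Proof of Theorem 2(2)

Take $q=\lfloor(\log\log m)/7\rfloor$ and $n=q^2$. We may assume that $q$ is large and $s\le q$. Put $a=\lceil\sqrt{qs}\rceil$ and $n'=\lfloor n/a\rfloor$.

Draw $v_1,\dots,v_n$ from Theorem 3, and fix $n'$ disjoint groups of $a$ indices. The auction has $n'$ bidders. Bidder $i$ has valuation $v_t$ for a uniformly random index $t$ in group $i$.

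Condition on the mechanism's coins and on all indices drawn, both for the samples and for the actual bidders. Call an actual bidder's index *fresh* if it was not sampled. Order $[n]$ with all other indices first, giving them the menu that offers only the empty bundle. Follow them with the fresh indices in arrival order.

The bundles of the fresh bidders then form a serial allocation for a fixed menu system. Their expected welfare is at most $7qn$.

In expectation at most $n's/a$ actual bidders are not fresh, and each contributes at most $2n$. The optimum is always at least $n'n/2$. Hence, for some fixed $v_1,\dots,v_n$,
$$\frac{\mathbb E[\mathrm{ALG}]}{\mathbb E[\mathrm{OPT}]}\le\frac{14q}{n'}+\frac{4s}{a}=O\big(\sqrt{s/q}\big).$$
For this fixed choice the bidders' valuations are independent, as required. A constant ratio therefore needs $\Omega(\log\log m)$ samples, and $O(\log\log m)$ samples suffice by [RuS26]. ∎

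## References

- **[AKS21]** S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021.
- **[Clk26]** Tight approximation bounds for clock auctions. arXiv:2612.15114, 2026.
- **[DKLRS24]** P. Dütting, T. Kesselheim, B. Lucier, R. Reiffenhäuser, S. Singla. Online combinatorial allocations and auctions with few samples. FOCS 2024.
- **[DNS06]** S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
- **[HU14]** M. Hardt, J. Ullman. Preventing false discovery in interactive data analysis is hard. FOCS 2014.
- **[JW99]** A. Juels, M. Wattenberg. A fuzzy commitment scheme. CCS 1999.
- **[KRTV13]** T. Kesselheim, K. Radke, A. Tönnis, B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. ESA 2013.
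- **[Li17]** S. Li. Obviously strategy-proof mechanisms. *American Economic Review*, 2017.
- **[PT23]** M. Pycia, P. Troyan. A theory of simplicity in games and mechanism design. *Econometrica*, 2023.
- **[Ron24]** S. Ron. Impossibilities for obviously strategy-proof mechanisms. SODA 2024.
- **[RS25]** S. Ron, D. Schoepflin. On the power of randomization for obviously strategy-proof mechanisms. arXiv:2502.11148, 2025.
- **[RuS26]** A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
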